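\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{Rq}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cG}{\mathcal G}
\newcommand{\mm}{\mathfrak m}
\newcommand{\sH}{\mathsf H}
\newcommand{\one}{\mathbf 1}
\newcommand{\ps}[2]{\langle #1\,|\,#2\rangle}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\step}[2]{\smallskip\noindent\underline{\textbf{Step #1:} #2.}\ }
\DeclareMathOperator{\sgn}{sgn}
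\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Gibbs measure of the focusing CS--DNLS equation]{On the Gibbs measure of the focusing Calogero--Sutherland derivative nonlinear Schr\"odinger equation at arbitrary mass}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The focusing Calogero--Sutherland derivative NLS on the torus is $L^2$--critical, and has solutions that blow up in finite time above the soliton mass $1$. We prove that its Gibbs measure on $L^2(\T)$ nevertheless exists at every mass, and even without a mass cutoff. The density with respect to the Gaussian measure lies in $L^1$ and in no $L^p$, $p>1$. We compute the measure exactly in action--angle variables. We also prove that almost every datum, whatever its mass, generates a global solution, defined modulo a constant phase, and that the Gibbs measure is invariant. The proof realizes the model as a continuum limit of the self--dual compactified Ruijsenaars--Schneider system.
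\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the statistical mechanics, at large mass, of the focusing Calogero--Sutherland derivative nonlinear Schr\"odinger equation on $\T=\R/2\pi\Z$,
\begin{equation}\label{CS}\tag{CS}
i\p_tu+\p_x^2u+2D\Pi(|u|^2)\,u=0 .
\end{equation}
Here $D=-i\p_x$, and $\Pi$ is the Szeg\H{o} projector onto the Hardy space $L^2_+(\T)$ of functions with nonnegative frequencies. Integrals over $\T$ are taken with respect to $\frac{dx}{2\pi}$. We write $\ps fg=\int f\bar g$, denote the associated norm by $\|\cdot\|$, and call $M=\|u\|^2$ the mass.

The equation was derived from the Calogero--Sutherland particle system by Abanov--Bettelheim--Wiegmann \cite{ABW}, and its Lax pair was studied on the line by G\'erard--Lenzmann \cite{GL}. On the torus, Badreddine \cite{Ba1} found an explicit formula for the solutions, proved global well--posedness in $L^2_+(\T)$ for $M<1$, and asked what happens at larger mass. Chen--Lenzmann \cite{CL} then constructed smooth solutions that blow up in finite time, for every mass in $(1,\infty)\setminus\{2\}$, and showed that these examples are unstable. See \cite{GP} for a spectral account of the blow--up, and \cite{KMV} for the Hamiltonian theory below the threshold. Without the Hardy condition, Chapouto--Forlano--Laurens \cite{CFL} proved local well--posedness in $H^s(\T)$, $s\ge\frac12$, for data of any size.

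Two questions remain once blow--up is known to occur. Does it happen for typical large data? Does it destroy thermal equilibrium, as it does for the quintic NLS? We show that, for the Gibbs ensemble, the answer to both is no.

We use the canonical form of the equation, given by the periodic version of the gauge transform of \cite{GL}. Put $\psi=\frac12\p_x^{-1}(|u|^2-M)$ and $v(t,x)=e^{ic(t)}(e^{-i\psi}u)(t,x-Mt)$. For a suitable real $c(t)$, equation \eqref{CS} becomes
\begin{equation}\label{G}\tag{CS$'$}
i\p_tv+\p_x^2v+(|D|\rho)\,v-\tfrac14\rho^2v=0,\qquad\rho=|v|^2 .
\end{equation}
The map $u\mapsto e^{-i\psi}u$ is a homeomorphism of $L^2(\T)$ and of each $H^k(\T)$, so our results transfer to \eqref{CS}. Let $H=-i\sgn D$ be the Hilbert transform. The Hamiltonian of \eqref{G} is
\begin{equation}\label{ham}
\int\Big(|\p_xv|^2-\frac12\rho|D|\rho+\frac1{12}\rho^3\Big)=E(v)+\frac{M^3}{12},\qquad E(v)=\Big\|\p_xv+\frac12vH\rho\Big\|^2,
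\end{equation}
where we used $\int(\rho+iH\rho)^3=M^3$. The three terms on the left scale in the same way. They balance on the solitons of mass one,
\begin{equation}\label{sol}
Q_r(x)=\frac{\sqrt{1-r^2}}{|1-re^{ix}|},\qquad E(Q_r)=0,
\end{equation}
which concentrate at a point as $r\to1$, at no cost in energy.

\subsection{Main results}
\textbf{Some notation.} We set $\jb n=(1+n^2)^{1/2}$ and $f\otimes g=\ps{\cdot}{g}f$. Functions and sequences also denote the corresponding multiplication operators. Fix $\beta>0$, and let $(g_n)_{n\in\Z}$ be independent standard complex Gaussians, $\E|g_n|^2=1$. Let $\mu_\beta$ be the law of
\[
v=\sum_{n\in\Z}\sigma_ng_ne^{inx},\qquad\sigma_n^2=\frac1{\beta(1+n^2)} .
\]
Since $v\notin H^{1/2}$ almost surely, the quartic term in \eqref{ham} needs a logarithmic counterterm proportional to the mass:
\begin{equation}\label{defV}
R(v)=\lim_{\ell\to\infty}\sum_{|k|\le\ell}|k|\Big(\frac12|\hat\rho(k)|^2-\sigma_k^2M\Big),\qquad V(v)=-R(v)+\frac1{12}\int\rho^3 .
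\end{equation}
The limit exists in $L^2(\mu_\beta)$ by Lemma~\ref{wick}.

\begin{theorem}\label{T1}
For every $\beta>0$ and every chemical potential $\alpha\in\R$,
\[
Z_{\beta,\alpha}=\int e^{\alpha M-\beta V}\,d\mu_\beta<\infty .
\]
Thus the Gibbs measure $d\nu_{\beta,\alpha}=Z_{\beta,\alpha}^{-1}e^{\alpha M-\beta V}d\mu_\beta$ is a probability measure equivalent to $\mu_\beta$. In particular, it is normalizable with any mass cutoff.
\end{theorem}

Above the soliton mass, this statement has no room to spare.

\begin{theorem}\label{T2}
Let $M_0>1$, and let $p_1,p_2\ge0$ satisfy $2p_1>1+p_2$. Then
\[
\int\one_{M\le M_0}\exp\Big(\beta p_1R-\frac{\beta p_2}{12}\int\rho^3\Big)d\mu_\beta=\infty .
\]
Hence $\one_{M\le M_0}e^{-\beta V}\notin L^p(\mu_\beta)$ for all $p>1$. Moreover, any increase of the quartic coupling, or decrease of the sextic one, makes the measure non--normalizable.
\end{theorem}

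We obtain Theorem~\ref{T1} by solving the model exactly. The Lax operator of \eqref{G} and the shift are the following operators on $L^2(\T)$:
\[
L_v=D+\tfrac12-vJ\bar v,\qquad J=\Pi-\tfrac12,\qquad S=e^{ix}.
\]
The actions will range over
\[
\cP=\{\gamma\in\ell^1(\Z)\;;\ \gamma_n>0\ \text{ and }\ \gamma_n+\gamma_{n+1}<1\ \text{ for all }n\}.
\]
Let $\tilde\mu_\beta$ be the law of the independent exponential variables $\gamma_n=\sigma_n^2|g_n|^2$. With $M=\sum\gamma_n$, put
\begin{gather}
\la_n(\gamma)=n+\frac{1+M}2-\sum_{k\le n}\gamma_k,\label{lambda}\\
\tilde V(\gamma)=-M\sum_n|n|(\gamma_n-\sigma_n^2)+\sum_{nk>0}\min(|n|,|k|)\gamma_n\gamma_k+\frac{M^3}{12}.\label{tV}
\end{gather}
Both series in \eqref{tV} converge $\tilde\mu_\beta$--almost surely. Together they are the renormalization of $-\frac12\sum|n-k|\gamma_n\gamma_k$.

\begin{theorem}\label{T3}
For $\mu_\beta$--almost every $v$, there is a unique $\gamma=\gamma(v)\in\cP$ such that $L_v$ has an orthonormal basis of eigenfunctions $(f_n)_{n\in\Z}$ with eigenvalues $\la_n(\gamma)$. One has $\sum\gamma_n=\|v\|^2$, and one can normalize $\ps v{f_n}>0$. Set $\theta_n(v)=\arg\ps{Sf_n}{f_{n+1}}$. Then $(\gamma,\theta)$ determines $v$ up to a constant phase, and for every Borel function $\Psi\ge0$,
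\begin{equation}\label{exact}
\int\Psi(\gamma(v),\theta(v))\,e^{-\beta V(v)}d\mu_\beta(v)=\int_{\cP}\int_{\T^\Z}\Psi(\gamma,\theta)\,e^{-\beta\tilde V(\gamma)}\,d\theta\,d\tilde\mu_\beta(\gamma),
\end{equation}
where $d\theta$ is the Haar probability measure.
\end{theorem}

There is no undetermined constant in \eqref{exact}, so it also computes the partition function. The blow--up threshold enters only through the exclusion rule $\gamma_n+\gamma_{n+1}<1$, which is automatic when $M\le1$.

We turn to the dynamics. The divergent counterterm in \eqref{defV} generates a rotation of the phase of $v$, so we work in the quotient metric space $\mathbf L^2=L^2(\T)/(v\sim e^{ic}v)$.

\begin{theorem}\label{T4}
There are a dense $G_\delta$ set $\cG\subset\mathbf L^2$, with $\mu_\beta(\cG)=1$ for every $\beta>0$, and a continuous flow $\Phi:\R\times\cG\to\cG$ with the following properties.
\begin{enumerate}
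\item Let $v_0\in\cG$, let $v_0^j\in C^\infty(\T)$ be any sequence converging to $v_0$ in $L^2$, and let $T>0$. For large $j$, the solution $v^j$ of \eqref{G} with datum $v_0^j$ is smooth on $[-T,T]$, and $v^j(t)\to\Phi_tv_0$ in $\mathbf L^2$, uniformly on $[-T,T]$.
\item Almost surely, $\Phi_t$ fixes $\gamma$ and sends $\theta_n$ to $\theta_n+2t\la_n$.
\item Every $\nu_{\beta,\alpha}$ is invariant, and every $\mu_\beta$ is quasi--invariant. The ergodic components of $\nu_{\beta,\alpha}$ are the Haar measures of the tori $\gamma=\mathrm{const}$.
\end{enumerate}
\end{theorem}

\begin{Rq}
As in \cite{Ba1}, rough solutions are understood as the unique limits of smooth ones. Unlike \cite{Ba1}, we work on all of $L^2(\T)$. The Hardy space is a $\mu_\beta$--null set.
\end{Rq}

\subsection{Other related equations}
For the focusing quintic NLS on $\T$, which is also $L^2$--critical, the Gibbs measure is normalizable exactly when the mass cutoff does not exceed the soliton mass. This problem goes back to Lebowitz--Rose--Speer \cite{LRS} and Bourgain \cite{Bo}, and was settled by Oh--Sosoe--Tolomeo \cite{OST}. For the local derivative NLS, the construction and the invariance were obtained at small mass in \cite{TT,NORS}. These constructions stay in a range of masses where the potential energy is controlled by the kinetic energy, or at its endpoint. We know of no earlier $L^2$--critical Schr\"odinger equation whose Gibbs measure exists beyond its blow--up threshold.

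Gibbs measures were studied in action--angle variables by McKean--Vaninsky \cite{MV} for the defocusing cubic NLS, and through an integrable lattice in \cite{Va}. Our product formulas are analogous to those found by G\'erard--Kappeler \cite{GK} for the Benjamin--Ono equation, and by Badreddine \cite{Ba2} for the defocusing version of \eqref{CS} on $L^2_+(\T)$.

Our lattice model is the compactified Ruijsenaars--Schneider system. Its self--duality is due to Ruijsenaars \cite{Ru}. Feh\'er--Klim\v{c}\'{\i}k \cite{FK} derived it from pairs of unitary matrices, and Feh\'er--Kluck \cite{FKl} treated general couplings, including those that correspond here to $M>1$. We reprove the part of this theory that we need. The new point is that its continuum limit, on Brownian data, is \eqref{G}. The duality then becomes a nonlinear Fourier transform which preserves Lebesgue measure exactly.

\subsection{Outline of the paper}
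Section~\ref{S2} reduces global existence to the absence of eigenvalues of $Se^{2itL_v}$. Section~\ref{S3} introduces the lattice model and proves a finite--dimensional form of \eqref{exact}. In Section~\ref{S4} we pass to the limit in its right--hand side, and show that random angles produce no eigenvalue at any time. Section~\ref{S5} treats the left--hand side. The four theorems are proved in Section~\ref{S6}, and Section~\ref{S7} lists some open problems.

\section{The Lax pair structure}\label{S2}

A \emph{triple} $(L,\Sigma,w)$ consists of a self--adjoint operator, a unitary operator and a vector in one Hilbert space. We write $\simeq$ for unitary equivalence. The \emph{moments} $\mm(L,\Sigma,w)$ are the numbers
\begin{equation}\label{mom}
\ps{e^{is_1L}\Sigma^{k_1}\cdots e^{is_dL}\Sigma^{k_d}w}{w},\qquad d\ge1,\quad s_i\in\R,\quad k_i\in\Z .
\end{equation}
Two triples with the same moments are equivalent after restriction to the cyclic subspaces of their vectors. In measure--theoretic statements we keep only rational $s_i$, so that $\mm$ takes values in a Polish space. We set $\mm(v)=\mm(L_v,S,v)$.

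\subsection{The explicit formula}
The following is the analogue on $L^2(\T)$ of the explicit formula of \cite{Ba1}. Lax pairs of this form appear on the line in \cite{KLV,KKK}.

\begin{prop}\label{lax}
Every smooth solution of \eqref{G} satisfies $(L_{v(t)},S,v(t))\simeq(L_{v_0},Se^{2itL_{v_0}},v_0)$.
\end{prop}

\begin{proof}
Let $B_v=D^2-2vJD\bar v+\frac14\rho^2$. Since $2JD=|D|$, the equation reads $i\p_tv=B_vv$. We claim that $i\p_tL_v=[B_v,L_v]$. The left--hand side is $-(B_vv)J\bar v+vJ\overline{(B_vv)}$. On both sides, the terms of degree two in $v$ are $vJ(D^2\bar v)-(D^2v)J\bar v$, and those of degree six are $-\frac14[\rho^2,vJ\bar v]$. With $f=D\rho$, the terms of degree four have the form $2vX\bar v$, where
\[
Xg=Jf\cdot Jg-J(g\,Jf)\ \text{ on the left},\qquad Xg=J(f\,Jg)-\tfrac14fg\ \text{ on the right}.
\]
These agree, as one sees by splitting $f$ and $g$ into nonnegative and negative frequencies.

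Let $\mathcal U(t)$ be the unitary propagator of $i\p_t-B_{v(t)}$, which preserves $C^\infty$. Then $v(t)=\mathcal Uv_0$ and $\mathcal U^*L_{v(t)}\mathcal U=L_{v_0}$. From $|D+1|=|D|+2J$ we get $[B_v,S]=2SL_v$. Hence $\frac d{dt}\mathcal U^*S\mathcal U=2i\,(\mathcal U^*S\mathcal U)L_{v_0}$, which gives the result.
\end{proof}

From \cite{CFL} we use only the following fact: a smooth datum has a unique maximal smooth solution, which continues as long as its Sobolev norms stay bounded. The quantities $\|L_v^kv\|$ are conserved, and $\|v\|_{H^k}\lesssim\|L_v^kv\|+C(\|v\|_{H^{k-1}})$ for $k\ge2$. So the solution continues as long as $\|v\|_{H^1}$ stays bounded.

\subsection{Potentials in $L^2(\T)$}
Let $m_\delta(v)$ be the supremum of $\int_I\rho$ over the arcs $I$ of length $\delta$. For real $|\kappa|\ge1$, the kernel of $\cR_0=(D+\frac12-i\kappa)^{-1}$ is $O(e^{-|\kappa|\operatorname{dist}(x,y)})$. With $m=m_{1/|\kappa|}(v)$, the Cauchy--Schwarz inequality gives
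\[
\|\cR_0v\|_{L^2\to L^\infty}\lesssim\sqrt m,\qquad\|\cR_0v\|_{L^2\to L^2}+\|\cR_0v\|_{L^\infty\to L^\infty}\lesssim\sqrt{m/|\kappa|} .
\]
In particular, $\|\bar v\cR_0v\|_{L^2\to L^2}\lesssim\sqrt{Mm}$. When $Mm$ is small we can therefore define
\[
\cR_v=\cR_0+\cR_0vJ(1-\bar v\cR_0vJ)^{-1}\bar v\cR_0 .
\]
This operator from $L^2$ to $C(\T)$ depends continuously on $v\in L^2$, and
\begin{equation}\label{res}
\|\kappa(\cR_v-\cR_0)f\|_{\infty}\lesssim\sqrt{Mm}\,\|f\|_\infty,\qquad\|\kappa(\cR_v-\cR_0)v\|\lesssim m\sqrt M .
\end{equation}
For bounded $v$ it equals $(L_v-i\kappa)^{-1}$. For any $v\in L^2$, \eqref{res} shows that $-i\kappa\cR_vf\to f$ as $\kappa\to\infty$ for smooth $f$. The range of $\cR_v$, which does not depend on $\kappa$, is thus dense. By the Trotter--Kato theorem \cite[Theorem VIII.22]{RS}, $\cR_v$ is the resolvent of a self--adjoint operator, still denoted $L_v$. Its domain lies in $W^{1,1}(\T)$, and there $L_vf=(D+\frac12)f-vJ(\bar vf)$. Each moment of $v$ is jointly continuous in $v\in L^2$ and in the $s_i$.

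\begin{lemma}\label{rigid}
\emph{(i)} Every $v\ne0$ is cyclic for the pair $(L_v,S)$, and $\mm$ is injective on $\mathbf L^2$.

\emph{(ii)} Let $(v_j)$ be bounded in $L^2$, with $\sup_jm_\delta(v_j)\to0$ as $\delta\to0$. If the spectral measures of $L_{v_j}$ at $v_j$ are tight, then $(v_j)$ is relatively compact in $L^2$.
\end{lemma}

\begin{proof}
(i) Suppose that $\mm(v)=\mm(v')$. Extend the equivalence of the cyclic subspaces by zero. The resulting operator commutes with $S$, so it is the multiplication by some $g\in L^\infty$. It intertwines $L_v$ and $L_{v'}$, and $gv=v'$, $\bar gv'=v$. For $f$ in the domain of $L_v$, the relation $L_{v'}(gf)=gL_vf$ therefore reduces to $(gf)'=gf'$. By \eqref{res}, $f=\cR_v1$ has no zero when $\kappa$ is large. Thus $g=(gf)/f$ is absolutely continuous, and $g'=0$. This proves injectivity, and the case $v'=v$ proves cyclicity.

(ii) Tightness gives $\sup_j\|v_j+i\kappa\cR_{v_j}v_j\|\to0$ as $\kappa\to\infty$. By \eqref{res}, the same holds with the compact operator $\cR_0$ in place of $\cR_{v_j}$.
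\end{proof}

\subsection{Extension of the flow}
Let $\cG$ be the set of $v_0\in\mathbf L^2$ such that, for every $t\in\R$, the spectral measure of $Se^{2itL_{v_0}}$ at $v_0$ has no atom. Having an atom of mass at least $1/n$ at some time $|t|\le n$ is a closed condition. Hence $\cG$ is a $G_\delta$ set.

\begin{prop}\label{flow}
There is a continuous flow $\Phi$ on $\cG$ which satisfies Theorem~\ref{T4}(1) and
\begin{equation}\label{defPhi}
\mm(\Phi_tv_0)=\mm(L_{v_0},Se^{2itL_{v_0}},v_0).
\end{equation}
\end{prop}

\begin{proof}
Let $v_0^j\to v_0\in\cG$ be smooth data, and let $t_j\to t$ with $t_j$ in the lifespan of $v^j$. By Proposition~\ref{lax}, $\mm(v^j(t_j))$ converges to the right--hand side of \eqref{defPhi}. In particular, $|v^j(t_j)|^2\frac{dx}{2\pi}$ converges weakly to a measure without atoms. Therefore $\sup_jm_\delta(v^j(t_j))\to0$ as $\delta\to0$. Now
\begin{equation}\label{GN}
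\|v\|_\infty^2\lesssim m_\delta(v)^{1/2}\|\p_xv\|+m_\delta(v)/\delta ,
\end{equation}
and $\|\p_xv\|\le E(v)^{1/2}+\sqrt M\|v\|_\infty^2$ by \eqref{ham}. It follows that $\|\p_xv^j(t_j)\|\le2E(v_0^j)^{1/2}+C$. If infinitely many $v^j$ blew up in $[-T,T]$, we could choose the $t_j$ so as to violate this bound. Hence $v^j$ is smooth on $[-T,T]$ for large $j$.

By Lemma~\ref{rigid}, $v^j(t_j)$ converges in $\mathbf L^2$ to the unique element satisfying \eqref{defPhi}. As the sequences $(t_j)$ and $(v_0^j)$ are arbitrary, the convergence is uniform on $[-T,T]$ and $\Phi$ is continuous. The invariance of $\cG$ and the group law follow from \eqref{defPhi}.
\end{proof}

\section{A self--dual lattice model}\label{S3}

\subsection{The matrices}
Let $N\ge3$ be odd and $\eps=2\pi/N$. We represent $\Z_N$ by the integers $|j|<N/2$, and put
\[
\cP_N=\{r\in\R^{\Z_N};\ r_j>0,\ r_j+r_{j+1}<1\},\qquad\T_N=\Big\{\theta\in\T^{\Z_N};\ \sum\theta_j=0\Big\}.
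\]
For $0<M<N/2$, let $\cP_{N,M}$ be the slice $\sum r_j=M$ of $\cP_N$, and set
\[
h=\frac{2\pi}{N-M},\qquad q=e^{ih},\qquad[t]=\frac{\sin(ht/2)}{\sin(h/2)} .
\]
Let $\mathsf s(t)=t-\lfloor t\rfloor-\frac12$ for $t\notin\Z$, and $\mathsf s=0$ on $\Z$. When $\sum r_j=M$, define for $j\in\Z$
\begin{equation}\label{pos}
x_j=\frac\eps h\Big(j+\frac12\Big)+\sum_{k\in\Z_N}r_k\,\mathsf s\Big(\frac{j+\frac12-k}N\Big),\qquad x_j^+=x_j+r_j=x_{j-1}+1 .
\end{equation}
Then $x_{j+N}=x_j+2\pi/h$ and $\sum_{|j|<N/2}hx_j=\pi$. So the matrix $U_r=\operatorname{diag}(e^{ihx_j})$ belongs to $\mathbb G=-SU(N)$. The conditions $r_j<1$ describe a Weyl alcove: every $U\in\mathbb G$ with simple spectrum is conjugate to $U_r$ for exactly one such $r$, which we call $r(U)$.

For $r\in\cP_{N,M}$, the intervals $I_j=[x_j,x_j^+]$ are disjoint. We define $a_j,b_j>0$ and a matrix $K=K(r)$ by
\begin{equation}\label{abK}
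a_j^2=[r_j]\prod_{l\ne j}\frac{[x_j^+-x_l]}{[x_j^+-x_l^+]},\qquad b_j^2=[r_j]\prod_{l\ne j}\frac{[x_j-x_l^+]}{[x_j-x_l]},\qquad K_{jk}=\frac{a_{j+1}b_k}{[x_{j+1}^+-x_k]} .
\end{equation}

\begin{lemma}\label{cauchy}
The matrix $K$ is orthogonal, $\det K=-1$, and $\sum a_j^2=\sum b_j^2=[M]$.
\end{lemma}

\begin{proof}
The function $F(t)=\prod_l[t-x_l^+]/[t-x_l]$ tends to $e^{\pm ihM/2}$ as $\im t\to\pm\infty$. Its partial fraction expansion, and that of $1/F$, give the two sums and read
\begin{equation}\label{PF}
\begin{split}
F(t)&=\cos\tfrac{hM}2-\sin\tfrac h2\sum b_k^2\cot\tfrac h2(t-x_k),\\
1/F(t)&=\cos\tfrac{hM}2+\sin\tfrac h2\sum a_k^2\cot\tfrac h2(t-x_k^+).
\end{split}
\end{equation}
Hence
\[
\frac{F(t')-F(t)}{[t'-t]}=\sum_k\frac{b_k^2}{[t-x_k][t'-x_k]} .
\]
Taking $t=x_j^+$ and $t'\to x_l^+$ yields $KK^T=1$. The determinant is constant on the convex set $\cP_N$. As $r\to0$, $K$ tends to the antiperiodic cyclic shift, whose determinant is $-1$.
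\end{proof}

For $(r,\theta)\in\cP_{N,M}\times\T_N$, we call $(U,A)=(U_r,e^{i\theta}K(r))\in\mathbb G^2$ a \emph{model pair}. By \eqref{abK},
\begin{equation}\label{rank1}
(qUA-AU)_{jk}=(q-1)\,w_j\,e^{ihx_k/2}b_k,\qquad w_j=e^{i\theta_j}e^{ihx_j/2}a_{j+1}.
\end{equation}

\subsection{The duality}
\begin{prop}\label{dual}
There is an open set $\Omega\subset\cP_{N,M}\times\T_N$ of full measure, and an involution $(r,\theta)\mapsto(\gamma,\theta')$ of $\Omega$ which preserves Lebesgue measure, such that
\begin{equation}\label{dualtriple}
(A,U,w)\simeq\big(e^{ihx(\gamma)},\ K(\gamma)^Te^{i\theta'},\ e^{ihx(\gamma)/2}b(\gamma)\big).
\end{equation}
\end{prop}

\begin{proof}
Put $c(U,A)=A^{-1}UAU^{-1}$. The matrix $qUA-AU$ has rank one exactly when $c(U,A)$ lies in the conjugacy class
\[
\mathcal C=\{q^{-1}(1+(e^{ihM}-1)\xi\otimes\xi)\;;\ |\xi|=1\}\subset SU(N).
\]
The involution $\iota(U,A)=(A^T,U^T)$ of $\mathbb G^2$ preserves Haar measure and transposes $c$. So it preserves the conjugacy class of $c$.

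\step{1}{Normal form}
For $C\in\mathcal C$ and $u_k=e^{ihx_k}$,
\begin{equation}\label{char}
\det(z-qCU_r)=\prod_k(z-u_k)-(e^{ihM}-1)\sum_k|\xi_k|^2u_k\prod_{l\ne k}(z-u_l).
\end{equation}
Let $r\in\cP_{N,M}$, and suppose that $CU_r=A^{-1}U_rA$ with $A\in\mathbb G$. Then \eqref{char} determines the $|\xi_k|$. They coincide with those of a model pair, so they are nonzero by \eqref{rank1}. After a diagonal conjugation we have $A^{-1}U_rA=K^{-1}U_rK$, that is, $A=e^{i\theta}K$. Thus every pair with $c\in\mathcal C$ and $r(U)\in\cP_{N,M}$ is conjugate to a model pair. The latter is unique, since $\theta_j=\arg A_{jj}$.

Let $\Omega$ be the set of $(r,\theta)$ such that $A$ has simple spectrum and $r(A)\in\cP_{N,M}$. By the above, $\iota$ induces an involution of $\Omega$. Transposing \eqref{rank1} and using $\sum a_j^2=\sum b_j^2$, we get \eqref{dualtriple}.

\step{2}{$\Omega$ has full measure}
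Fix $r$, and let $\zeta_n$ be the eigenvalues of $\operatorname{diag}(z)K$. The product $\prod_{m\ne n}(\zeta_m-\zeta_n)(\zeta_m-q\zeta_n)$ is a homogeneous polynomial in $z$. The principal minors of $K$ are nonzero, being Cauchy determinants up to nonzero factors. Hence the $|\zeta_n|$ are distinct when the $|z_j|$ have very different sizes, and the polynomial is not zero. So for almost every $\theta$, the spectrum of $A$ is simple and disjoint from that of $qA$.

For such $\theta$, let $\gamma=r(A)$ and $y=x(\gamma)$. The matrix $qUAU^{-1}=A(1+(e^{ihM}-1)\xi\otimes\xi)$ is a unitary rank--one perturbation of $A$. Its eigenvalues strictly interlace those of $A$, and their total counterclockwise displacement is $hM$. There is thus $k\in\Z$ such that $y_n<y_{n-1+k}+1<y_{n+1}$ for all $n$, and
\[
M=\sum_{|n|<N/2}(y_{n-1+k}+1-y_n)=M+k(N-M).
\]
So $k=0$, which means that $\gamma\in\cP_{N,M}$.

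\step{3}{The measure}
Let $\chi_j$ be continuous probability densities on $SU(N)$, invariant under conjugation, whose supports shrink to $\mathcal C$. Let $\Psi$ be continuous on $\mathbb G^2$, invariant under simultaneous conjugation, and supported where $r(U)$ lies in a compact subset of $\cP_{N,M}$. We claim that, for a constant $c_{N,M}>0$,
\begin{equation}\label{haar}
\lim_j\iint\Psi(U,A)\,\chi_j(c(U,A))\,dU\,dA=c_{N,M}\iint\Psi(U_r,e^{i\theta}K(r))\,dr\,d\theta .
\end{equation}
Let $\bar\Psi(r,B)$ be the mean of $\Psi(U_r,A)$ over the torus of those $A\in\mathbb G$ with $A^{-1}U_{r(B)}A=B$. Apply Weyl's integration formula to $U$, and then in reverse to $B=A^{-1}U_rA$. The two Vandermonde factors cancel. After the substitution $B=CU_r$, the integral on the left of \eqref{haar} becomes a constant times $\int\chi_j(C)\mathcal I(C)\,dC$, where
\[
\mathcal I(C)=\int dr\int_{SU(N)}\delta\big(r(gCg^{-1}U_r)-r\big)\,\bar\Psi(r,gCg^{-1}U_r)\,dg .
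\]

Let $C\in\mathcal C$. The vector $\xi$ of $gCg^{-1}$ is uniform on the sphere, so $(|\xi_k|^2)$ is uniform on the simplex. Put $r'=r(gCg^{-1}U_r)$ and $\Delta(r)=\prod_{k<l}|u_k-u_l|$. The $N-1$ free coefficients of \eqref{char} are affine functions of $(|\xi_k|^2)$, with Jacobian proportional to $\Delta(r)$. As functions of $r'$, they have Jacobian proportional to $\Delta(r')$. By Step 1, all $\xi_k$ are nonzero on the compact level set $r'=r$. So $g\mapsto r'$ is a submersion there, and near $r$ the law of $r'$ has density proportional to $\Delta(r')/\Delta(r)$.

By the submersion property, $\mathcal I$ is well defined by the coarea formula, and continuous, near $\mathcal C$. This also justifies the manipulation of $\delta$ above. At $r'=r$ the density does not depend on $r$, and by Step 1 the function $\bar\Psi$ equals the mean of $\Psi(U_r,e^{i\theta}K)$ over $\T_N$. This proves \eqref{haar}.

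Every function in $C_c(\Omega)$ extends to a $\Psi$ such that \eqref{haar} applies to both $\Psi$ and $\Psi\circ\iota$. The two left--hand sides are equal, so the involution preserves $dr\,d\theta$.
\end{proof}

\subsection{The lattice energy}
We regard $v\in\C^{\Z_N}$ as a function on the points $\eps j$, each with weight $1/N$. Norms, Fourier coefficients, $\rho$, $M$ and $m_\delta$ are defined accordingly. Put $(\p v)_j=(v_{j+1}-v_j)/\eps$, so that
\[
\|\p v\|^2=\sum\omega(n)|\hat v(n)|^2,\qquad\omega(t)=\frac{2-2\cos\eps t}{\eps^2} .
\]
Write $v_j=\sqrt{Nr_j}\,e^{i\phi_j}$ and $\theta_j=\phi_{j+1}-\phi_j$. Then $\sum r_j=M$. If $r\in\cP_N$, this attaches $(A,U,w)$ to $v$. We define $\mm_N(v)$ by \eqref{mom}, with $A^{\lfloor s/h\rfloor}$ and $U$ in place of $e^{isL}$ and $\Sigma$.

The lattice energy is $E_N=2\eps^{-2}([M]-\re\Tr A)$. By Lemma~\ref{cauchy}, it is a sum of squares:
\begin{equation}\label{Ephys}
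E_N=\eps^{-2}\sum_j\big|a_{j+1}e^{i\phi_{j+1}}-b_je^{i\phi_j}\big|^2 .
\end{equation}
On the other hand, with $y=x(\gamma)$ we have $(q^{1/2}-q^{-1/2})\Tr A=\sum(e^{ih(y_{n-1}+1/2)}-e^{ih(y_n-1/2)})$. Thus $\Tr A=\sum[\gamma_n]e^{i(\eps n+hs_n)}$, where $s_n=\sum_k\gamma_k\,\mathsf s(\frac{n-k}N)$, and
\begin{equation}\label{Eact}
E_N=\frac2{\eps^2}\Big([M]-\sum[\gamma_n]\Big)+\sum[\gamma_n]\,\omega\Big(n+\frac h\eps s_n\Big).
\end{equation}

For $|n|<N/2$, set
\[
\sigma_{N,n}^2=\frac1{\beta(1+\omega(n))}\asymp\sigma_n^2,\qquad d_N(n)=\frac{\sin\eps|n|}\eps\Big(1-\frac{2|n|}N\Big),\qquad c_N=\sum d_N(n)\sigma_{N,n}^2 .
\]
Let $v^N=\sum\sigma_{N,n}g_ne^{inx}$, restricted to the lattice, and let $\gamma_n^N=\sigma_{N,n}^2|g_n|^2$. Let $\mu_N$ and $\tilde\mu_N$ be their laws. Using \eqref{Ephys} in the first formula and \eqref{Eact} in the second, define
\[
V_N(v)=E_N-\|\p v\|^2+c_NM+\frac{M^3}{12},\qquad\tilde V_N(\gamma)=E_N-\sum\omega(n)\gamma_n+c_NM+\frac{M^3}{12}.
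\]

From now on we fix a cutoff $M_0>0$, and implicit constants may depend on $M_0$ and $\beta$. Put
\begin{align*}
W_N&=\one_{r\in\cP_N,\,M\le M_0}\,e^{-\beta V_N},&W&=\one_{M\le M_0}\,e^{-\beta V},\\
\tilde W_N&=\one_{\gamma\in\cP_N,\,M\le M_0}\,e^{-\beta\tilde V_N},&\tilde W&=\one_{\gamma\in\cP,\,M\le M_0}\,e^{-\beta\tilde V}.
\end{align*}
We normalize all Haar measures. The map $(v_j/\sqrt N)\mapsto(\hat v(n))$ is unitary, so
\[
d\mu_N=\Big(\prod\sigma_{N,n}^{-2}\Big)e^{-\beta(M+\|\p v\|^2)}dr\,d\phi,\qquad d\tilde\mu_N=\Big(\prod\sigma_{N,n}^{-2}\Big)e^{-\beta(M+\sum\omega(n)\gamma_n)}d\gamma .
\]
Applying Proposition~\ref{dual} on each slice, we obtain for every Borel $\Psi\ge0$
\begin{equation}\label{exactN}
\int\Psi(\mm_N(v))\,W_N\,d\mu_N=\iint\Psi(\tilde\mm_N(\gamma,\theta'))\,\tilde W_N\,d\theta'\,d\tilde\mu_N ,
\end{equation}
where $\tilde\mm_N$ denotes the moments of the right--hand side of \eqref{dualtriple}.

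\section{The continuum limit in the action--angle variables}\label{S4}

\subsection{The weight}
\begin{lemma}\label{actlim}
Let $\gamma_n=\sigma_n^2|g_n|^2$. Then $\tilde W_N(\gamma^N)\to\tilde W(\gamma)$ in $L^1$.
\end{lemma}

\begin{proof}
We have $\gamma_n^N\to\gamma_n$ and $\gamma^N_n\lesssim\gamma_n$, so the indicator functions converge almost surely. We drop the superscript $N$. Since $[t]=t+\frac{h^2}{24}(t-t^3)+O(h^4t)$, the first term of \eqref{Eact} tends to $-\frac1{12}(M^3-\sum\gamma_n^3)$.

In the second term, replacing $[\gamma_n]$ by $\gamma_n$ and $h/\eps$ by $1$ costs $O(\sum\gamma_n\jb n/N)=o(1)$. We then expand $\omega$, using $\omega''(t)=2\cos\eps t$. The second order remainder tends to $\sum\gamma_n\bar s_n^2$, where $\bar s_n=-\frac12\sum_k\sgn(n-k)\gamma_k$. The intervals with centers $\bar s_n$ and lengths $\gamma_n$ tile $(-\frac M2,\frac M2)$, so
\begin{equation}\label{tile}
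\sum\Big(\gamma_n\bar s_n^2+\frac{\gamma_n^3}{12}\Big)=\frac{M^3}{12}.
\end{equation}
The two limits therefore cancel.

The first order term is $-\frac12\sum d(n,k)\gamma_n\gamma_k$, where $d(n,k)=(\omega'(k)-\omega'(n))\,\mathsf s(\frac{n-k}N)$. The function $d$ is symmetric and Lipschitz, uniformly in $N$. It satisfies $d(n,0)=d_N(n)$ and converges to $|n-k|$. Hence
\[
\tilde V_N=-M\sum d_N(n)(\gamma_n-\sigma_{N,n}^2)+\frac12\sum\big(d_N(n)+d_N(k)-d(n,k)\big)\gamma_n\gamma_k+\frac{M^3}{12}+o(1),
\]
and the error is uniformly bounded when $M\le M_0$. The coefficients of the double sum are $O(\min(|n|,|k|))$. The single sum converges in $L^2$ and the double sum converges by domination. So $\tilde V_N\to\tilde V$ in probability.

It remains to bound $\E\tilde W_N^2$. When $M\le M_0$, the double sum is at most a constant times
\[
\Big(\sum|n|^{1/2}\gamma_n\Big)^2\lesssim1+\sum|n|\,\big(\gamma_n-\jb n^{-7/4}\big)_+ .
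\]
Any fixed number of modes contributes a bounded amount, because of the cutoff. For $p\in\R$ and $|n|\ge n_0(p)$, we have uniformly in $N$
\[
\log\E\,e^{p\,d_N(n)(\gamma_n-\sigma_{N,n}^2)}\lesssim_p n^{-2},\qquad\log\E\,e^{p|n|(\gamma_n-\jb n^{-7/4})_+}\lesssim e^{-c|n|^{1/4}}.
\]
Independence and the Cauchy--Schwarz inequality conclude the proof.
\end{proof}

\subsection{The infinite matrix}
For $\gamma\in\cP$, define $a,b,K$ by \eqref{abK}, with indices in $\Z$, with $[t]=t$, and with $(\gamma_n,\la_n,\la_n+\gamma_n)$ in place of $(r_n,x_n,x_n^+)$. Let $\tilde\mm(\gamma,\theta)$ denote the moments of the triple $(\la,K^Te^{i\theta},b)$ on $\ell^2(\Z)$. In the rest of this section, constants may depend on $\gamma$.

\begin{lemma}\label{infinite}
The matrix $K$ is orthogonal, $a_n^2\asymp b_n^2\asymp\gamma_n$, $\sum b_n^2=\sum\gamma_n$, and
\begin{equation}\label{Tbound}
K_{n-1,m}=\delta_{nm}+T_{nm},\qquad|T_{nm}|\lesssim\frac{\sqrt{\gamma_n\gamma_m}}{\jb{n-m}} .
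\end{equation}
The map $\tilde\mm$ is injective. If $(\gamma^N_n,\theta_n^N)\to(\gamma_n,\theta_n)$ for each $n$, with $0<\gamma_n^N\lesssim\gamma_n$, then $\tilde\mm_N(\gamma^N,\theta^N)\to\tilde\mm(\gamma,\theta)$.
\end{lemma}

\begin{proof}
By \eqref{pos}, $x_n(\gamma^N)\to\la_n$. Since $\sup(\gamma_n+\gamma_{n+1})<1$, the gaps between the intervals $I_n$ are bounded below, uniformly for large $N$. So the $l$--th factor of each product in \eqref{abK} is $e^{O(\gamma_l)}$. Also, the denominator of $K_{n-1,m}$, $m\ne n$, is bounded below in modulus by a constant times the distance from $n$ to $m$ in $\Z_N$. By dominated convergence, $a$, $b$ and each row and column of $K(\gamma^N)$ converge in $\ell^2$. Hence $K(\gamma^N)$ and its transpose converge strongly. This gives orthogonality, the convergence of the moments, and \eqref{Tbound} for $m\ne n$. For $m=n$, use $K_{n-1,n}>0$ and $1-K_{n-1,n}^2=\sum_{m\ne n}T_{nm}^2$.

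The vector $b$ is cyclic for $\la$, so $\tilde\mm$ determines the triple up to equivalence. The set $\{\la_n\}$ determines $M$ through its spacings. It then determines its own labelling, because $\la_n-n\to\frac{1-M}2$ as $n\to+\infty$. This gives $\gamma$. A unitary operator which commutes with $\la$ and fixes $b$ is the identity, and this gives $\theta$.
\end{proof}

\subsection{Absence of eigenvalues at all times}
The next result gives both the uniform integrability of $W_N$ and the almost sure global existence. The idea is that an eigenvalue at a given point $x$ and time $t$ imposes three real conditions on the angles, while the pair $(t,x)$ sweeps out a set of dimension less than three.

\begin{prop}\label{noeig}
Let $\gamma\in\cP$ satisfy $\gamma_n\lesssim_\eta\jb n^{-2+\eta}$ for all $\eta>0$. For almost every $\theta\in\T^\Z$, none of the operators $K^Te^{i(\theta+2t\la)}$, $t\in\R$, has an eigenvalue.
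\end{prop}

\begin{proof}
An exponent $s+$ stands for $s+\eta$, with $\eta>0$ arbitrarily small. If $f$ is an eigenvector with eigenvalue $e^{-ix}$, then
\begin{equation}\label{eig}
Kf=e^{i\vartheta}f,\qquad\vartheta_n=\theta_n+2t\la_n+x .
\end{equation}

\step{1}{A virial identity}
We argue as in \cite{CL,GP}. Let $a'_n=a_{n+1}$. By definition, $(\la_n-\la_m)K_{nm}=(a'\otimes b-K)_{nm}$. Hence, as $s\to0$,
\[
\frac{e^{is\la}K-Ke^{is\la}}{is}=\int_0^1e^{is\tau\la}(a'\otimes b-K)e^{is(1-\tau)\la}\,d\tau\longrightarrow a'\otimes b-K
\]
strongly. If $f\in\ell^2$ solves \eqref{eig}, then $\ps{(e^{is\la}K-Ke^{is\la})f}{Kf}=0$. Therefore $\|f\|^2=\ps fb\ps{a'}{Kf}$. So a nonzero solution has $\ps fb\ne0$, and the space of solutions has dimension at most one.

\step{2}{A Fredholm problem}
Choose $\phi$ with $\phi_{n+1}-\phi_n=\vartheta_n$. Put $f=e^{i\phi}g$, $T^\phi=e^{-i\phi}Te^{i\phi}$, and $(\nabla g)_n=g_{n-1}-g_n$. Then \eqref{eig} reads $(\nabla-T^\phi)g=0$. We use the Hilbert spaces of sequences
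\[
\mathcal X=\Big\{g\;;\ \sum\jb n^{-1/2}|g_n|^2<\infty\Big\},\qquad\mathcal Y=\nabla\mathcal X\oplus\C\delta_0,\qquad\|\nabla g+c\delta_0\|_{\mathcal Y}^2=\|g\|_{\mathcal X}^2+|c|^2 .
\]
The definition of $\mathcal Y$ is consistent, because no nonzero element of $\mathcal X$ is constant on both half--lines. Coordinates are continuous on $\mathcal Y$, finitely supported sequences are dense, and $\|\delta_k\|_{\mathcal Y}\lesssim\jb k^{1/4}$. By \eqref{Tbound},
\begin{equation}\label{Tsum}
\sum_k\jb k^{1/4}\big(|T_{km}|+|T_{mk}|\big)\lesssim\jb m^{-7/4+}.
\end{equation}
Thus $T^\phi$ belongs to the separable Hilbert space $\mathcal B$ of Hilbert--Schmidt operators $\mathcal X\to\mathcal Y$, and it depends continuously on $\phi\in\T^\Z$. The operator $\nabla-T^\phi$ is Fredholm of index $-1$. Let $\mathcal Z$ be the closed set of those $B\in\mathcal B$ for which $\nabla-B$ is not injective.

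Suppose that $T^\phi\in\mathcal Z$. An element $g$ of the kernel is $O(\jb n^{1/4})$, so $\nabla g=O(\jb n^{-7/4+})$ by \eqref{Tsum}. As $g\in\mathcal X$, its limits at $\pm\infty$ vanish, and $g_n=O(\jb n^{-3/4+})$. So $g\in\ell^2$. By Step 1 the kernel has dimension one, and the cokernel has dimension two.

A functional on $\mathcal Y$ which annihilates the range is given by $\delta_k\mapsto\bar\psi_k$, where
\[
\psi_k=O(\jb k^{1/4}),\qquad\psi_{k+1}=\big((1+T^\phi)^*\psi\big)_k .
\]
As before, $\psi_k=\psi_{\pm\infty}+O(\jb k^{-3/4+})$ as $k\to\pm\infty$. Since $1+T^\phi$ is unitary on $\ell^2$, the solutions in $\ell^2$ are the multiples of $\psi^0_k=g_{k-1}$. This sequence does define a functional on $\mathcal Y$, by the decay of $\nabla g$. The cokernel therefore also contains an element $\psi^1$ with a nonzero limit at one end.

\step{3}{Three independent conditions}
Call $\phi$ \emph{generic} if $\sin(\phi_{k+1}-\phi_k)$ tends to zero neither as $k\to+\infty$ nor as $k\to-\infty$. For a finite set $I\subset\Z$, the torus $\T^I$ acts smoothly on $\mathcal B$ by $\alpha\cdot B=e^{-i\alpha}Be^{i\alpha}$. Let $T^\phi\in\mathcal Z$ with $\phi$ generic. We claim that there are a neighborhood $\mathcal O$ of $T^\phi$, a set $I$ of three indices, and a smooth map $\mathcal F:\mathcal O\to\R^3$, such that
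\begin{equation}\label{chart}
\mathcal F=0\ \text{ on }\mathcal Z\cap\mathcal O,\qquad\p_\alpha\mathcal F(\alpha\cdot B)|_{\alpha=0}\ \text{ is invertible for all }B\in\mathcal O .
\end{equation}

We use the Lyapunov--Schmidt reduction. Let $g$ span the kernel. For $B$ near $T^\phi$, there is a unique $g(B)\in g+g^\perp$ such that $(\nabla-B)g(B)$ is orthogonal to the range of $\nabla-T^\phi$. It is smooth in $B$, and it spans the kernel of $\nabla-B$ when $B\in\mathcal Z$. For $\psi$ in the cokernel, let $\mathcal F_\psi(B)$ be the value of the functional $\psi$ on $(\nabla-B)g(B)$. Then $\mathcal F_\psi$ vanishes on $\mathcal Z$. Its derivative at $T^\phi$ with respect to $\alpha_k$ is
\[
\p_k\mathcal F_\psi=i\Big(\bar\psi_k\sum_{m\ne k}T^\phi_{km}g_m-g_k\sum_{n\ne k}\bar\psi_nT^\phi_{nk}\Big).
\]
As $|k|\to\infty$, the second term is $O(a_k|k|^{-7/4+})$. Since $b_mf_m=O(\jb m^{-7/4+})$, the first sum is
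\[
e^{-i\phi_k}a_k\sum_{m\ne k}\frac{b_mf_m}{\la_k+\gamma_k-\la_m}=e^{-i\phi_k}\frac{a_k}k\big(\ps fb+o(1)\big).
\]
Therefore
\begin{equation}\label{asy}
\frac k{a_k}\,\p_k\mathcal F_\psi=ie^{-i\phi_k}\,\bar\psi_{\pm\infty}\ps fb+o(1),\qquad k\to\pm\infty .
\end{equation}
For $\psi^0$, the equations for $g$ and $\psi^0$ give exactly $\p_k\mathcal F_{\psi^0}=i(|g_{k-1}|^2-|g_k|^2)$. This is nonzero for some $k=k_0$.

Take $\mathcal F=(\im\mathcal F_{\psi^0},\mathcal F_{\psi^1})\in\R\times\C$ and $I=\{k_0,k,k+1\}$. Let $k$ tend to the end where $\psi^1$ has a nonzero limit, along a sequence with $|\sin(\phi_{k+1}-\phi_k)|\ge c>0$. By \eqref{asy}, after rescaling and along a subsequence, the columns $k$ and $k+1$ of the Jacobian matrix tend to $(0,z_1)$ and $(0,z_2)$, with $z_1,z_2$ linearly independent over $\R$. The column $k_0$ has a nonzero first entry. This proves \eqref{chart}.

\step{4}{The size of an orbit}
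Now let the $\phi_n$ be independent and uniform, and put $\theta_n=\phi_{n+1}-\phi_n$, which has law $d\theta$. Define $\chi=\chi(t,x)$ by $\chi_0=0$ and $\chi_{n+1}-\chi_n=2t\la_n+x$. We must show that, almost surely, the set
\[
\Gamma_\phi=\{T^{\phi+\chi(t,x)}\;;\ t,x\in\R\}\subset\mathcal B
\]
does not meet $\mathcal Z$. Almost surely, all the sequences $\phi+\chi(t,x)$ are generic. Indeed, $\la_{k+1}-2\la_k+\la_{k-1}\to0$, so otherwise $\theta_{k+1}-2\theta_k+\theta_{k-1}$ would tend to $0$ modulo $\pi$ at one end.

Let $\chi'=\chi(t',x')$. The variables $e^{i(\phi_m-\phi_k)}$, $m\ne k$, are orthonormal, and
\[
|(\chi-\chi')_k-(\chi-\chi')_m|\lesssim|k-m|\big(|x-x'|+(\jb k+\jb m)|t-t'|\big).
\]
So $\E\|T^{\phi+\chi}-T^{\phi+\chi'}\|_{\mathcal B}^2$ is at most a constant times
\[
\sum_{k\ne m}\jb k^{-\frac32+}\jb m^{-\frac32+}\Big(|x-x'|^2+\frac{(\jb k+\jb m)^{6/5}}{|k-m|^{4/5}}|t-t'|^{6/5}\Big)\lesssim|x-x'|^2+|t-t'|^{6/5}.
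\]
Here the coefficient of $|t-t'|^{6/5}$, summed over $|m|\le|k|$, is $O(\jb k^{-11/10+})$. The increments are polynomials of degree two in the $e^{\pm i\phi_n}$, so by hypercontractivity all their moments are comparable. By Kolmogorov's criterion, $(t,x)\mapsto T^{\phi+\chi}$ is almost surely locally H\"older, with any exponents smaller than $\frac35$ in $t$ and $1$ in $x$. Hence $\Gamma_\phi$ has Hausdorff dimension at most $\frac53+1<3$.

\step{5}{Conclusion}
Countably many neighborhoods $\mathcal O$ from Step 3 cover all the points $T^\phi\in\mathcal Z$ with $\phi$ generic. Fix one of them, with its set $I$. By \eqref{chart} and the implicit function theorem, the set $\{(\alpha,B)\;;\ \alpha\cdot B\in\mathcal Z\cap\mathcal O\}$ is contained in countably many Lipschitz graphs $\alpha=\alpha_j(B)$. If $\dim\Gamma_\phi<3$, the sets $\alpha_j(\Gamma_\phi)$ are null in the three--dimensional torus $\T^I$. Thus $\Gamma_{\phi+\alpha}=\alpha\cdot\Gamma_\phi$ misses $\mathcal Z\cap\mathcal O$ for almost every $\alpha$.

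The event that $\Gamma_\phi$ meets $\mathcal Z\cap\mathcal O$ is $\sigma$--compact, and $\phi+\alpha$ has the same law as $\phi$. By Fubini's theorem, this event has probability zero.
\end{proof}

\section{The continuum limit in the physical variables}\label{S5}

We use standard facts on Gaussian measures, for which we refer to \cite{LT}. In particular, the trigonometric polynomials $v^N$ converge to $v$ in probability in $C^s(\T)$, for every $s<\frac12$.

\subsection{The quartic term}
Let $R_{N,\ell}=\sum_{|k|\le\ell}d_N(k)(\frac12|\hat\rho(k)|^2-\sigma_{N,k}^2M)$, with $k\in\Z_N$, and let $R_N$ be the full sum. We allow $N=\infty$, with $d_\infty(k)=|k|$ and $\mu_\infty=\mu_\beta$.

\begin{lemma}\label{wick}
The limit $R=R_\infty$ exists, and $\|R_N-R_{N,\ell}\|_{L^2(\mu_N)}\lesssim\ell^{-1/2}$, uniformly in $N\le\infty$. Moreover, $R_N(v^N)\to R(v)$ in $L^2$.
\end{lemma}

\begin{proof}
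We drop the index $N$, and decompose a finite sum over $\ell<|k|\le\ell'$ into Wiener chaoses. We use $0\le d(k)\le|k|$, and $|\sigma_{n+k}^2-\sigma_k^2|\lesssim|n||k|^{-3}$ for $|n|\le|k|/2$.

The mean is $\sum_kd(k)\big(\frac12\sum_n\sigma_n^2\sigma_{n+k}^2-\sigma_k^2\sum_n\sigma_n^2\big)$. Separating the regions $|n|\le|k|/3$ and $|n+k|\le|k|/3$, we see that the bracket is $O(|k|^{-3}\log(2+|k|))$.

The second chaos is $\sum_ne_n(|\hat v(n)|^2-\sigma_n^2)$, with $e_n=\sum_kd(k)(\sigma_{n+k}^2-\sigma_k^2)$. Here $e_n=O(|n|/\ell)$ for $|n|\le\ell/2$, and $e_n=O(|n|)$ in general. Its variance is therefore $\sum e_n^2\sigma_n^4\lesssim1/\ell$.

The variance of the fourth chaos is $\lesssim\sum_{|k|>\ell}k^2(\sum_n\sigma_n^2\sigma_{n+k}^2)^2\lesssim1/\ell$. The last assertion follows, since $R_{N,\ell}(v^N)$ converges for each fixed $\ell$.
\end{proof}

\begin{lemma}\label{expint}
For every $p>0$, if $\eta>0$ is small enough, then for all $\delta>0$,
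\[
\limsup_{N\to\infty}\int\one_{M\le M_0,\ m_\delta\le\eta}\ e^{p((R_N)_++\|v\|_\infty^3)}\,d\mu_N<\infty .
\]
\end{lemma}

\begin{proof}
Let $\kappa=\frac1{200}$, and choose $C_1$ such that $\|y\|_{C^{1/2-\kappa}}\le C_1$ has $\mu_N$--probability at least $\frac12$ for all $N$. Let $t\ge1$. By Gaussian isoperimetry, outside a set of measure $Ce^{-ct^2}$ we can write $v=y+f$, with $y$ as above and $\|f\|_{H^1}\le t$.

Suppose that $M\le M_0$ and $m_\delta(v)\le\eta$. We may decrease $\delta$, so that $m_\delta(y)\le\eta$. Then $\|f\|\lesssim1$ and $m_\delta(f)\le4\eta$. For large $N$, the lattice form of \eqref{GN} gives $\|f\|_\infty^2\lesssim\sqrt\eta\,t+\delta^{-1}$. By interpolation and the usual product estimate,
\[
\big\||f|^2\big\|_{H^{1/2}}^2\lesssim\|f\|_\infty^2\,t,\qquad\big\|\rho-|f|^2\big\|_{H^{1/2-2\kappa}}^2\lesssim1+\|f\|_{H^{1/2}}^2\lesssim t .
\]
Take $\ell=t^{20}$. Dropping the counterterm, which has a favorable sign, we get $R_{N,\ell}\lesssim\|f\|_\infty^2t+\ell^{4\kappa}t$. By Lemma~\ref{wick} and hypercontractivity, $|R_N-R_{N,\ell}|\le1$ outside a set of measure $Ce^{-c\ell^{1/4}}$. Altogether, outside a set of measure $Ce^{-ct^2}$,
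\[
(R_N)_++\|v\|_\infty^3\le C\sqrt\eta\,t^2+C_\delta t^{3/2},
\]
where $C$ and $c$ do not depend on $\eta,\delta,N$. It suffices to take $pC\sqrt\eta<c$.
\end{proof}

\subsection{Expansion of the energy}
Let $(\sH f)_k=\frac1N\sum_{l\ne k}\cot\frac{\eps(k-l)}2f_l$ be the discrete Hilbert transform. Its symbol is $-i\sgn(n)(1-\frac{2|n|}N)$. If $f^N\to f$ in $C^{1/3}(\T)$, then $\sH f^N-Hf\to0$ uniformly on the lattice, by comparison of Riemann sums.

\begin{prop}\label{physlim}
$W_N(v^N)\to W(v)$ in probability. Moreover, there is $\eta>0$ such that, for all $\delta>0$,
\[
\limsup_{N\to\infty}\int\one_{m_\delta\le\eta}\,W_N^2\,d\mu_N<\infty .
\]
\end{prop}

\begin{proof}
\step{1}{An identity}
Let $r_*=\max r_j=\|v\|_\infty^2/N$ and $\tau=\max_k\sum_lr_l/\jb{k-l}\ge r_*$, with distances taken in $\Z_N$. Assume that $M\le M_0$ and that $\tau$ is small. For $s\in I_k$, $s'\in I_l$ and $0<|k-l|<N/2$, we have $s-s'=(k-l)(1+O(r_*))$ and $h=\eps(1+O(r_*))$. Hence
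\[
\tfrac h2\cot\tfrac h2(s-s')=\tfrac\eps2\cot\tfrac\eps2(k-l)+O(r_*/|k-l|).
\]
The logarithm of each factor in \eqref{abK} is, up to sign, the integral of this kernel over $s'\in I_l$. Therefore
\begin{equation}\label{abexp}
\log\frac{a_k^2}{r_k}=\frac\eps2(\sH\rho)_k+O(r_*\tau+N^{-2}),\qquad\log\frac{b_k^2}{r_k}=-\frac\eps2(\sH\rho)_k+O(r_*\tau+N^{-2}).
\end{equation}
Note that $\eps\|\sH\rho\|_\infty\lesssim\tau$ and $\|v\sH\rho\|\lesssim\|v\|_\infty^2$. Inserting \eqref{abexp} in \eqref{Ephys} gives
\[
E_N=\|\p v+\Xi+e\|^2,\qquad\Xi_j=\frac{(v\sH\rho)_{j+1}+(v\sH\rho)_j}4,\qquad\|e\|\lesssim\tau\|v\|_\infty^2+N^{-1}.
\]
We have $2\re(\bar v_{j+1}\p v_j)=\p\rho_j+\eps|\p v_j|^2$ and $2\re(\bar v_j\p v_j)=\p\rho_j-\eps|\p v_j|^2$. Using the symbol of $\sH$, we find
\[
2\re\ps{\p v}\Xi=-\frac12\sum_kd_N(k)|\hat\rho(k)|^2+\frac{\eps^2}4\ps{|\p v|^2}{\sH\p\rho}.
\]
This is the same multiplier $d_N$ as in Lemma~\ref{actlim}, which is why one counterterm serves both sides of \eqref{exactN}. We conclude that
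\begin{equation}\label{VN}
V_N=-R_N+\|\Xi+e\|^2+\frac{M^3}{12}+\mathcal E,\qquad\mathcal E=2\re\ps{\p v}e+\frac{\eps^2}4\ps{|\p v|^2}{\sH\p\rho}.
\end{equation}

\step{2}{Convergence}
The variables $\|v^N\|_{C^{1/3}}$ and $\|\p v^N\|^2/N$ are bounded in probability. Where they are bounded, $r\in\cP_N$ almost surely for large $N$, $\tau\lesssim N^{-1}\log N$, and $\|\sH\p\rho\|_\infty\lesssim N^{2/3}\log N$. So $\|e\|\to0$ and $\mathcal E\to0$. Also, $\|\Xi\|^2\to\frac14\|vH\rho\|^2=\frac1{12}(\int\rho^3-M^3)$. With Lemma~\ref{wick}, this gives $V_N\to V$ in probability. Since $\mu_\beta(M=M_0)=0$, the first assertion follows.

\step{3}{The $L^2$ bound}
If $m_\delta\le\eta$ and $N$ is large, then $\tau\le2\eta$. Let $C_0=1+4/\beta$. Suppose first that $\|\p v\|^2\le C_0N$. Then
\[
\tau\lesssim\Big(\sum r_l^2\Big)^{1/2}\lesssim N^{-1/2}\|v\|_\infty,\qquad\|\sH\p\rho\|_\infty\le\sqrt N\|\p\rho\|\lesssim N\|v\|_\infty ,
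\]
so $|\mathcal E|\lesssim1+\|v\|_\infty^3$. Suppose next that $\|\p v\|^2>C_0N$. Then $\|v\|_\infty^2\lesssim\|\p v\|\lesssim N$ and $\eps^2\|\sH\p\rho\|_\infty\lesssim\tau$, so $|\mathcal E|\lesssim1+\eta\|\p v\|^2$. By \eqref{VN},
\[
-V_N\le R_N+C(1+\|v\|_\infty^3)+C\eta\|\p v\|^2\,\one_{\|\p v\|^2>C_0N}.
\]
Since $\beta\|\p v^N\|^2\le\sum_{|n|<N/2}|g_n|^2$,
\[
\int\exp\Big(\frac\beta4\|\p v\|^2\,\one_{\|\p v\|^2>C_0N}\Big)d\mu_N\le1+e^{-\beta C_0N/4}2^N\le2 .
\]
For small $\eta$, we conclude by Lemma~\ref{expint} and the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Convergence of the Lax operator}
\begin{lemma}\label{laxlim}
Each moment in $\mm_N(v^N)$ converges in probability to the corresponding moment in $\mm(v)$. Moreover, uniformly over all lattice functions with $r\in\cP_N$ and $M\le M_0$,
\begin{equation}\label{rhomom}
\ps{U^kw}w=\hat\rho(-k)+O_k(1/N).
\end{equation}
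\end{lemma}

\begin{proof}
Passing to subsequences, we may assume that $v^N\to v$ in $C^{1/3}$. Conjugate $(A,U,w)$ by $\operatorname{diag}(e^{i\phi_j-ihx_j/2})$. Then $U$ is unchanged, and
\[
w_{j-1}=a_je^{i\phi_j},\qquad A_{j-1,k}=\frac{(q-1)\,a_je^{i\phi_j}\,b_ke^{-i\phi_k}}{e^{ih(x_j^+-x_k)}-1}.
\]
By \eqref{abexp}, for $k\ne j$,
\[
A_{j-1,k}=-\frac{ih}N\,\frac{v^N_j\,\overline{v^N_k}}{1-e^{i\eps(j-k)}}\Big(1+O\Big(\frac{\log N}N\Big)\Big).
\]
By unitarity, $|A_{j-1,j}|=1+O(N^{-2})$. The argument of this entry is $h(1-r_j)/2$, so $A_{j-1,j}=1+\frac{ih}2+O(N^{-2})$. Now $(1-e^{is})^{-1}=\frac12+\frac i2\cot\frac s2$ and $Jf=\frac12\int f+\frac i2Hf$. So for every trigonometric polynomial $f$,
\[
\frac{Af-f}{ih}-L_vf\longrightarrow0\qquad\text{uniformly on the lattice}.
\]

Identify lattice functions with trigonometric polynomials of degree less than $N/2$. Since $v$ is bounded, trigonometric polynomials form a core for $L_v$. By Trotter's approximation theorem \cite[Chapter 1, Theorem 6.5]{EK}, $A^{\lfloor s/h\rfloor}\to e^{isL_v}$ strongly. Also $U\to S$ strongly, because $hx_j=\eps j+O(1/N)$, and $\sqrt Nw\to v$ in $L^2$. The first assertion follows.

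For the second, let $\im(ht)=1$. The product defining $F$ gives
\[
1/F(t)=1+\tfrac h2\sum r_l\cot\tfrac h2(t-x_l^+)+O(h^2).
\]
By \eqref{PF}, $\sum(a_l^2-r_l)\cot\frac h2(t-x_l^+)=O(h)$. Taking Fourier coefficients in $\re(ht)$, we get $\sum(a_l^2-r_l)e^{ikhx_l^+}=O_k(h)$. Since $\ps{U^kw}w=\sum a_l^2e^{ikh(x_l^+-1)}$, this proves \eqref{rhomom}.
\end{proof}

\section{Proof of Theorems~\ref{T1}--\ref{T4}}\label{S6}

The decay hypothesis of Proposition~\ref{noeig} holds $\tilde\mu_\beta$--almost surely, by the Borel--Cantelli lemma.

\begin{proof}[Proof of Theorem~\ref{T3}]
\step{1}{The right--hand side of \eqref{exactN}}
We couple the Haar measures of $\T_N$ and $\T^\Z$ by changing only the last coordinate. By Lemmas~\ref{actlim} and \ref{infinite}, for every bounded continuous function $\Psi$ of finitely many moments,
\begin{equation}\label{lim}
\int\Psi(\mm_N)\,W_N\,d\mu_N\longrightarrow\iint\Psi(\tilde\mm)\,\tilde W\,d\theta\,d\tilde\mu_\beta .
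\end{equation}

\step{2}{No concentration}
Let $\eta$ be given by Proposition~\ref{physlim}. Testing $\rho(x)\rho(y)$ against the Fej\'er kernel gives $m_{1/\ell}^2\lesssim\frac1\ell\sum_{|k|<\ell}|\hat\rho(k)|^2$. By \eqref{rhomom} and \eqref{lim}, with $\Sigma=K^Te^{i\theta}$,
\[
\limsup_{N\to\infty}\int\one_{m_{1/\ell}>\eta}W_N\,d\mu_N\le\iint\one\Big\{\frac1\ell\sum_{|k|<\ell}|\ps{\Sigma^kb}b|^2\ge c\eta^2\Big\}\tilde W\,d\theta\,d\tilde\mu_\beta .
\]
By Proposition~\ref{noeig}, $\Sigma$ almost surely has no eigenvalue. By Wiener's lemma and dominated convergence, the right--hand side tends to zero as $\ell\to\infty$. Together with the $L^2$ bound of Proposition~\ref{physlim}, this shows that $W_N(v^N)$ is uniformly integrable. So it converges to $W(v)$ in $L^1$.

\step{3}{Identification}
By Lemma~\ref{laxlim} and \eqref{lim}, the image of $W\,d\mu_\beta$ under $\mm$ equals the image of $\tilde W\,d\theta\,d\tilde\mu_\beta$ under $\tilde\mm$. Letting $M_0\to\infty$ removes the cutoff, by monotone convergence. The map $\tilde\mm$ is Borel and injective, so its range and its inverse are Borel. As $e^{-\beta V}>0$, for $\mu_\beta$--almost every $v$ there is a unique $(\gamma,\theta)$ with $\mm(v)=\tilde\mm(\gamma,\theta)$, and \eqref{exact} holds. Both $v$ and $b$ are cyclic, so
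\begin{equation}\label{model}
(L_v,S,v)\simeq(\la,K^Te^{i\theta},b).
\end{equation}
Since $b_n>0$ and $K_{n,n+1}>0$, the coordinates $(\gamma,\theta)$ are those of the statement. They determine $v$ in $\mathbf L^2$ by Lemma~\ref{rigid}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
First let $\gamma\ge0$ be finitely supported, with $\gamma_n+\gamma_{n+1}\le1$. The intervals with centers $n+\bar s_n$ and lengths $\gamma_n$ do not overlap, and their total length is $M$. The integral of $s^2$ over their union is thus at least $M^3/12$. By \eqref{tile}, this means that
\begin{equation}\label{bog}
\frac12\sum_{n,k}|n-k|\gamma_n\gamma_k\le\sum_nn^2\gamma_n .
\end{equation}

Now let $M_0\ge2$ be an integer, and put $\ell=4M_0$. For $\gamma\in\cP$ with $M\le M_0$, apply \eqref{bog} to the modes $|n|\le\ell$. Dropping nonpositive terms, we get from \eqref{tV}
\[
\frac{M^3}{12}-\tilde V\le\sum_{|n|\le\ell}n^2\gamma_n+\ell M_0\sum_{|n|>\ell}\gamma_n+M_0\Big(\sum_{|n|>\ell}|n|(\gamma_n-\sigma_n^2)\Big)_+ .
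\]
We multiply by $\beta$, exponentiate, and integrate, using $e^{s_+}\le1+e^s$. The low modes give the factor $\prod_{|n|\le\ell}(1+n^2)$. For $|n|>\ell$, the coefficient of $|g_n|^2$ is at most $2M_0/|n|\le\frac12$. Since $\log\E e^{s|g_n|^2}\le s+s^2$ for $0\le s\le\frac12$, the high modes give at most
\[
2\exp\sum_{|n|>\ell}\frac{\ell M_0+4M_0^2}{n^2}\le e^{CM_0}.
\]
By \eqref{exact}, with an absolute constant $C$,
\[
\int\one_{M\le M_0}\,e^{\beta M^3/12-\beta V}\,d\mu_\beta\le e^{CM_0\log M_0}.
\]
Summing over unit ranges of the mass, we obtain
\[
Z_{\beta,\alpha}\le\sum_{M_0\ge2}\exp\Big(|\alpha|M_0+CM_0\log M_0-\frac\beta{12}(M_0-2)^3\Big)<\infty .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T4}]
Take $\cG$ and $\Phi$ from Proposition~\ref{flow}, which gives (1). By \eqref{exact}, \eqref{model} and Proposition~\ref{noeig}, $\mu_\beta(\cG)=1$. In particular, $\cG$ is dense. If $v\in\cG$ has coordinates $(\gamma,\theta)$, then \eqref{defPhi} gives $\mm(\Phi_tv)=\tilde\mm(\gamma,\theta+2t\la)$. This is (2).

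The translation of $\theta$ preserves the right--hand side of \eqref{exact} and the mass, and $\mm$ is a Borel injection on $\mathbf L^2$. Hence $\nu_{\beta,\alpha}$ is invariant, and the equivalent measure $\mu_\beta$ is quasi--invariant.

Finally, let $(k_n)\ne0$ be a finitely supported sequence of integers. By \eqref{lambda}, $\sum k_n\la_n$ is an affine function of $\gamma$, in which the coefficients of $\gamma_{m+1}$ and $\gamma_m$ differ by $k_m$. It is not constant, so it vanishes with probability zero. By Kronecker's theorem, the flow is ergodic on almost every torus.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
Let $Q=Q_r$ be the soliton \eqref{sol}, and let $\Lambda=\|\p_xQ\|$, which tends to infinity as $r\to1$. The function $Q^2$ is the Poisson kernel, and $\p_xQ=-\frac12QH(Q^2)$. Hence
\[
\frac12\int Q^2|D|Q^2=\sum_{k\ge1}kr^{2k}=2\Lambda^2,\qquad\frac1{12}\int Q^6=\Lambda^2+\frac1{12}.
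\]
Let $y$ have law $\mu_\beta$, and put $v=Q+y$. A translation by $Q$ multiplies the $L^2(\mu_\beta)$ norm of a Gaussian polynomial of degree four by $O(\Lambda^4)$. So for $\ell=\Lambda^8$, Lemma~\ref{wick} shows that $(R-R_{\infty,\ell})(v)$ is bounded in $L^2$. As in the proof of Lemma~\ref{expint}, with $\kappa=\frac1{200}$,
\[
\sum_{|k|\le\ell}|k|\,\big|\widehat{\rho-Q^2}(k)\big|^2=O(\ell^{4\kappa}\Lambda)=o(\Lambda^2)
\]
in probability. The counterterm is $O(\log\Lambda)$. Therefore, in probability,
\[
R(v)=(2+o(1))\Lambda^2,\qquad\frac1{12}\int|v|^6=(1+o(1))\Lambda^2 .
\]
The Cameron--Martin density of the translation is $\exp(-\beta\Lambda^2+O(\Lambda))$ in probability. The event $\|y\|\le\sqrt{M_0}-1$ has a fixed positive probability, and on it $\|v\|^2\le M_0$. The integral is thus at least $c\exp\big(\beta(2p_1-p_2-1-o(1))\Lambda^2\big)$, which is unbounded as $r\to1$.
\end{proof}

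\section{Final remarks and open problems}\label{S7}

1. The Hardy space $L^2_+(\T)$ carries its own formal Gibbs measure. Our lattice has no counterpart of this subspace, and we do not know whether that measure exists at all masses.

\smallskip
2. On $\{M\le1\}$, the right--hand side of \eqref{exact} is the Gibbs weight of a quadratic Hamiltonian in unconstrained actions. For $M>1$ the exclusion rule removes a set of positive measure. We expect, but have not proved, that the partition function at fixed mass is smooth and fails to be analytic at each positive integer.

\smallskip
3. By scaling, \eqref{exact} holds on circles of any length. It turns the thermodynamic limit into a problem about a one--dimensional lattice gas with a nearest--neighbor exclusion. It would be interesting to use it to construct an invariant Gibbs state of the focusing equation on the line.

\end{document}
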